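\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bp}{\bar p}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\E}{\mathbb{E}}

\title{Tight Bounds for Vector-Valued Subspace Sketches\\ with Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a matrix $A$ with $d$ columns, $\widetilde O(d^{\max\{1,p/2\}}/\eps^2)$ reweighted rows preserve $\|Ax\|_p^p$ up to a factor $1\pm\eps$ for all $x$. We study the vector-valued problem, in which each row is replaced by a linear map $A_i$ into an arbitrary normed space $X$, and the function to be preserved is $\sum_i\|A_ix\|_X^p$. We ask:
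\begin{center}\emph{How many terms must be kept?}\end{center}
For every $p>1$ we show that the worst-case answer is
\[
\Theta_p\big(d^{(p+1)/2}/\eps^2\big),
\]
with no logarithmic factors. The upper bound holds for all $\eps$, and the lower bound holds once $d=\Omega(\log^2(1/\eps))$. In particular, although sums of norms have sparsifiers of nearly linear size, sums of squares of norms need $d^{3/2}$ terms.

The lower bound holds against arbitrary linear embeddings. It therefore determines the dimension $N$ needed to embed $d$-dimensional subspaces of $L_p(X)$ into $\ell_p^N(X)$, for the worst Banach space $X$. As further applications, we find the optimal size $\Theta(d^{3/2}/\eps^2)$ of spectral sparsifiers for symmetric submodular hypergraphs on $d$ vertices, and we show that the mixed norm $\ell_2(\ell_1)$ has no sparsifiers of size $d\operatorname{polylog}d$.
\end{abstract}

\section{Introduction}

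One of the simplest ways to compress a data set is to keep a few of its items and reweight them. Li, Wang and Woodruff~\cite{LWW21} introduced the \emph{subspace sketch problem} to study the limits of this and of every other method. Given a matrix $A$ with $d$ columns, how much must be stored to approximate $\Phi(Ax)$, and how does the answer depend on $\Phi$?

Much is known when $\Phi=\|\cdot\|_p^p$. Sampling by Lewis weights gives $\widetilde O(d^{\max\{1,p/2\}}/\eps^2)$ rows that work for all $x$~\cite{BLM89,Tal90,LT91,CP15}.\footnote{The notation $\widetilde O$ and $\widetilde\Omega$ hides factors polynomial in $\log(d/\eps)$.} For $1\le p\le2$ the logarithms can be removed~\cite{BSS12,RR26,DK26}. For $1\le p<2$, Li~\cite{Li26} proved a matching $\widetilde\Omega(d/\eps^2)$ lower bound for arbitrary embeddings, answering the main question left open in~\cite{LWW21}.

In many problems, however, a data item contributes a vector of residuals and not a single one. This happens in group regression, for hypergraphs, and for sums of submodular functions. This paper is about the resulting problem.

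\begin{definition}
Let $X$ be a normed space, let $A_1,\dots,A_n:\R^d\to X$ be linear, and let $g_i(x)=\|A_ix\|_X$. An \emph{$\eps$-sparsifier} of $\sum_ig_i^p$ is a vector $w\in\R_{\ge0}^n$ such that
\[
\sum_{i=1}^nw_i\,g_i(x)^p=(1\pm\eps)\sum_{i=1}^ng_i(x)^p\qquad\text{for all }x\in\R^d.
\]
Its \emph{size} is the number of nonzero weights.
\end{definition}

Since $X$ is arbitrary, the $g_i$ can be any seminorms on $\R^d$. Jambulapati, Lee, Liu and Sidford~\cite{JLLS23} proved that $\widetilde O(d/\eps^2)$ terms suffice when $p=1$, exactly as for scalar rows. For $p>1$ they recovered the scalar bound under a smoothness assumption on the sum. Moreover, if correctness is required only for each fixed $x$, then $O(d^{\max\{1,p/2\}}/\eps^2)$ sampled terms suffice for any seminorms (Remark~\ref{rem:foreach}). It is therefore natural to expect the scalar bound to hold in general. This leads to our main question.
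\begin{center}\emph{How many terms are needed to preserve a sum of $p$-th powers of arbitrary norms?}\end{center}

\subsection{Our Contributions}

We answer this question up to constant factors for every $p>1$. The scalar bound fails by a polynomial factor. Throughout, $p>1$ is fixed, and $c,C>0$ are constants that depend only on $p$ unless stated otherwise.

\begin{theorem}\label{thm:ub}
For every $d\ge1$ and $\eps\in(0,1)$, every finite sum of $p$-th powers of seminorms on $\R^d$ has an $\eps$-sparsifier of size at most $Cd^{(p+1)/2}/\eps^2$.
\end{theorem}

\begin{theorem}\label{thm:lb}
If $e^{-c\sqrt d}\le\eps\le c$, there is a sum of $p$-th powers of seminorms on $\R^d$ for which every $\eps$-sparsifier has size at least $cd^{(p+1)/2}/\eps^2$. This holds even if the guarantee is required only for $x\in\{0,1\}^d$.
\end{theorem}

Unlike in~\cite{LWW21}, even integers $p$ are not exceptional. We now turn to applications.

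\paragraph{Subspace Embeddings.}
An embedding need not be a reweighting: it may use entirely new maps $U_j:\R^d\to X$. This freedom does not help. For a Banach space $X$, let $N_p(d,\eps;X)$ be the least $N$ such that every $d$-dimensional subspace of $L_p(X)$ embeds linearly into $\ell_p^N(X)$ with distortion $1+\eps$.

\begin{theorem}\label{thm:embed}
For every Banach space $X$ and $\eps\in(0,1)$, we have $N_p(d,\eps;X)\le Cd^{(p+1)/2}/\eps^2$. If $e^{-c\sqrt d}\le\eps\le c$, there is a finite-dimensional space $X$, within Banach--Mazur distance $8/5$ of $\ell_1^{\dim X}$, such that $N_p(d,\eps;X)\ge cd^{(p+1)/2}/\eps^2$.
\end{theorem}

\paragraph{Arbitrary Data Structures.}
Suppose that a list $g_1,\dots,g_n$ is public and the input is a subset $W\subseteq[n]$. A \emph{for-all sketch} is a randomized data structure which, with probability $0.9$, approximates $\sum_{i\in W}g_i(x)^p$ up to a factor $1\pm\eps$ for all $x$ simultaneously.

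\begin{corollary}\label{cor:bits}
Every list has a for-all sketch of $O(d^{(p+1)/2}\eps^{-2}\log n)$ bits. If $e^{-c\sqrt d}\le\eps\le c$, there is a list for which every for-all sketch needs $\Omega(d^{(p+1)/2}\eps^{-2})$ bits.
\end{corollary}

\paragraph{Submodular Hypergraphs.}
In a symmetric submodular hypergraph, each hyperedge $e$ carries a symmetric submodular function $f_e$ on its subsets, with $f_e(\emptyset)=0$. The spectral energy is $\sum_e\hat f_e(x)^2$, where $\hat f_e$ is the Lov\'asz extension~\cite{LM18,Yos19}. A spectral sparsifier is a sparsifier of this sum. Nearly linear size is possible for ordinary hypergraphs~\cite{Lee23,JLS23}, and for the cut function $\sum_ef_e$ of a symmetric submodular hypergraph~\cite{JLLS23}. These two results have no common generalization.

\begin{corollary}\label{cor:submod}
For $e^{-c\sqrt d}\le\eps\le c$, the worst-case size of a spectral $\eps$-sparsifier of a symmetric submodular hypergraph on $d$ vertices is $\Theta(d^{3/2}/\eps^2)$.
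\end{corollary}

\paragraph{Mixed Norms.}
The norms in Theorem~\ref{thm:lb} are built for the purpose, but the scalar bound already fails for a classical space. The reason is the existence of short locally decodable codes.

\begin{theorem}\label{thm:mixed}
There is an absolute constant $\eps_0>0$ such that, for infinitely many $d$, some sum $\sum_i\|A_ix\|_1^2$ on $\R^d$ has no $\eps_0$-sparsifier of size less than
\[
d\cdot\exp\left(c\,\frac{(\log\log d)^2}{\log\log\log d}\right).
\]
\end{theorem}

Our upper bound is an existence theorem; we do not give an efficient algorithm. We also leave open the exact exponent for $\ell_2(\ell_1)$; see Remark~\ref{rem:ldc}.

\subsection{Connection with Banach Space Theory}

Estimating $N_p(d,\eps;\R)$ is a classical problem in the local theory of Banach spaces; see the survey~\cite{JS01}. For constant $\eps$ the exponent of $d$ is $\max\{1,p/2\}$, and the Euclidean space attains it. Theorem~\ref{thm:embed} solves the vector-valued problem in the worst case over $X$. The extremal example is of a different kind. It consists of many overlapping copies of $\ell_1^{\sqrt d}$, each slightly renormed. The optimal embedding is obtained by selecting and rescaling coordinates.

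\subsection{Comparison with Prior Work}

The closest work is~\cite{JLLS23}. Without a smoothness assumption, the best upper bound we know from that line of work is $\widetilde O(d^{2-1/p}/\eps^2)$ for $1\le p\le2$. The same method gives $\widetilde O(d^{(p+1)/2}/\eps^2)$ for $p\ge2$. Thus Theorem~\ref{thm:ub} lowers the exponent for every $1<p<2$, and it removes all logarithms for $p\ge2$. Manoj and Ovsiankin~\cite{MO25} obtained the scalar bound, up to logarithms, for several families of mixed norms whose inner norm is smooth or has the same exponent as the outer norm. We know of no earlier lower bound, for any $p$, that exceeds the scalar one.

Several of our tools are standard.
\begin{itemize}
\item Graphs of low-degree polynomials form the designs of Nisan and Wigderson~\cite{NW94}.
\item Perturbing a norm independently in exponentially many directions is a familiar way to produce many normed spaces (see~\cite{Pis15}). Related constructions exist for submodular functions~\cite{BH11}.
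\item Locally decodable codes were used to construct examples in Banach space theory in~\cite{BNR12}.
\item Our covering argument shifts a log-concave measure, as in the proof of the dual Sudakov inequality~\cite{LT91} and as in~\cite{JLLS23}.
\item Repeated halving by random signs goes back to~\cite{Tal90}. Our choice of a measure on each dual ball is in the spirit of the change of density of Lewis~\cite{Lew78}.
\end{itemize}

\subsection{Our Techniques}

\paragraph{Warmup: An $\Omega(d^{3/2})$ Lower Bound for $p=2$.}
Identify the $d=k^2$ coordinates with the plane $\F_k^2$. To each line we attach $M$ seminorms that read only its $k$ coordinates and are bounded by $\|\cdot\|_1/k$. Consider a query with signs on one line and zeros elsewhere. The seminorms of that line take values of order $1$. Every other line sees at most one nonzero coordinate, so its seminorms are at most $1/k$. After squaring, all $k^2$ other lines together contribute only $O(M)$.

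The lines therefore behave like $k^2$ independent spaces of dimension $k$, although they share only $k^2$ coordinates. A line has $e^{\Omega(k)}$ nearly orthogonal sign vectors, and a norm can be raised at each of them independently. With $M=\Theta(k)$, some query singles out any given subset of the $M$ seminorms, so few of them can be dropped. This gives $\Omega(k^3)$. For general $p$ we use $k^p$ curves in place of lines, and we take $M=\Theta(k/\eps^2)$.

\paragraph{Arbitrary Embeddings.}
We let the norm of $X$ depend on exponentially many random bits. An embedding has only polynomially many parameters, so it must read most of the bits that the original sum reads. A query with random signs on the whole plane shows that a coordinate of $\ell_p^N(X)$ which reads the bits of $u$ different terms has cost of order $u^p$. Since $p>1$, sharing a coordinate does not pay.

\paragraph{The Upper Bound.}
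Let $K=\{x:\frac1m\sum_{i\le m}g_i(x)^p\le1\}$, and take $p\le2$ for this discussion. At most an $s^{-p}$ fraction of the terms can have size $s$ at a point of $K$. The number of terms needed is then governed by $\max_ss^pH(s)$, where $H(s)$ is the metric entropy of $K$ at scale $s$. A volume argument gives $H(s)\lesssim d/s$, up to a logarithm. Our example shows that this is sharp at $s=\sqrt d$.

The main point is that $H$ decays faster beyond $\sqrt d$. A packing of size $e^{O(q)}$ is witnessed by $e^{O(q)}$ linear functionals. On these functionals each $g_i$ behaves like an $L_q$-norm, which is smooth. A fixed point argument chooses the $L_q$-norms before the packing is known, and yields
\[
H(s)\lesssim\frac ds\min\Big\{1,\Big(\frac d{s^2}\Big)^{p-1}\Big\}.
\]
The same fixed point builds a barrier into the measure that we shift, which removes the logarithm. Now $s^pH(s)$ peaks at $s=\sqrt d$ and decays geometrically on both sides, so chaining loses only a constant.

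\section{Preliminaries}

We write $r=\lceil p\rceil$, and $\F_k$ for the field with $k$ elements.

\begin{lemma}\label{lem:moments}
Let $S=\sum_ia_i\sigma_i$, where the $\sigma_i$ are $4$-wise independent uniform signs. Then $\E|S|\ge\|a\|_2/\sqrt3$. If the signs are independent, then also $\Pr\{S\ge\|a\|_2/2\}\ge3/32$.
\end{lemma}
\begin{proof}
We have $\E S^2=\|a\|_2^2$ and $\E S^4\le3\|a\|_2^4$. The first claim follows from H\"older's inequality. The second follows from the Paley--Zygmund inequality and symmetry.
\end{proof}

\begin{lemma}\label{lem:design}
Let $k$ be a sufficiently large power of two, and let $B=\lfloor k^p\rfloor$.
\begin{enumerate}
\item[(i)] There are functions $P_1,\dots,P_B:\F_k\to\F_k$, including all constant functions, any two of which agree at fewer than $r$ points.
\item[(ii)] There is a set $Y\subseteq\{\pm1\}^k$ of size $\lceil e^{k/100}\rceil$ such that $|\ip y{y'}|\le k/4$ for distinct $y,y'\in Y$, and $\E_{y\in Y}\ip ay^2\le2\|a\|_2^2$ for all $a\in\R^k$.
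\end{enumerate}
\end{lemma}
\begin{proof}
For (i), use polynomials of degree less than $r$; there are $k^r\ge B$ of them. For (ii), choose the vectors independently at random. By Hoeffding's inequality, a given pair fails with probability at most $2e^{-k/32}$. A given off-diagonal entry of $\E_{y\in Y}yy^T$ exceeds $1/k$ in absolute value with probability at most $2e^{-|Y|/(2k^2)}$. A union bound finishes the proof.
\end{proof}

\begin{lemma}\label{lem:sens}
For seminorms $g_1,\dots,g_m$ on $\R^d$, we have
\[
\sum_i\sup_x\frac{g_i(x)^p}{\sum_jg_j(x)^p}\le d^{\max\{1,p/2\}},
\]
where the suprema are over the $x$ with nonzero denominator.
\end{lemma}
\begin{proof}
Choose $a_i$ with $|\ip{a_i}\cdot|\le g_i$ and with equality at a point attaining the $i$-th supremum. It suffices to treat $g_i=|\ip{a_i}\cdot|$, and we may assume that the $a_i$ are nonzero and span $\R^d$. By Lewis's theorem~\cite{Lew78}, after a linear change of variables, $\sum_i\|a_i\|_2^{p-2}a_ia_i^T=I$. Hence
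\[
\sum_i\|a_i\|_2^p=d\qquad\text{and}\qquad\|x\|_2^2=\sum_i\|a_i\|_2^{p-2}\ip{a_i}x^2.
\]
The second identity gives $\|x\|_2^p\le d^{\max\{0,p/2-1\}}\sum_i|\ip{a_i}x|^p$, by Cauchy--Schwarz if $p\le2$ and by H\"older if $p>2$. The $i$-th supremum is thus at most $d^{\max\{0,p/2-1\}}\|a_i\|_2^p$.
\end{proof}

\begin{remark}\label{rem:foreach}
Sample terms with probabilities proportional to the suprema in Lemma~\ref{lem:sens}. By Chebyshev's inequality, $O(d^{\max\{1,p/2\}}/\eps^2)$ samples approximate the sum at any fixed $x$ with probability $0.9$.
\end{remark}

We shall also use three classical facts.

\begin{lemma}[Borell; {\cite[Appendix III]{MS86}}]\label{lem:borell}
Let $z$ have a log-concave density and let $g$ be a seminorm. If $\Pr\{g(z)>a\}\le\delta\le1/4$, then $\Pr\{g(z)>ta\}\le(2\delta)^{t/2}$ for all $t\ge1$.
\end{lemma}

\begin{lemma}[{\cite{BCL94}}]\label{lem:smooth}
For $q\ge2$ and $u,v\in L_q$, we have $\frac12(\|u+v\|_q^2+\|u-v\|_q^2)\le\|u\|_q^2+(q-1)\|v\|_q^2$.
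\end{lemma}

\begin{lemma}[Dudley; {\cite[Chapter 11]{LT91}}]\label{lem:dudley}
Let $\mathcal T\subset\R^m$ be a bounded set containing $0$, and let $\mathcal N(u)$ be the least number of Euclidean balls of radius $u$ that cover it. For independent uniform signs $\sigma_i$,
\[
\E\sup_{t\in\mathcal T}\Big|\sum_i\sigma_it_i\Big|\le C\int_0^\infty\sqrt{\log\mathcal N(u)}\,du.
\]
\end{lemma}

\section{An $\Omega(d^{(p+1)/2}\eps^{-2})$ Lower Bound}\label{sec:lb}

We first reduce the problem to the construction of a gadget on one curve, and then build the gadget from submodular functions. Let $k$, $B$, $P_b$ and $Y$ be as in Lemma~\ref{lem:design}.

\subsection{Placing Gadgets on Curves}

Let $U=\F_k\times\{\pm1\}$, and index vectors in $\{\pm1\}^k$ by $\F_k$. For such a vector $y$ and $I\subseteq\F_k$, let $e(y,I)\in\{0,1\}^U$ be the indicator of $\{(j,y_j):j\in I\}$. Put $e(y)=e(y,\F_k)$.

\begin{definition}
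An \emph{$(M,h,\kappa)$-gadget} consists of seminorms $\gamma_1,\dots,\gamma_M$ on $\R^U$, a set $\Xi=-\Xi\subseteq\{\pm1\}^M$, and vectors $y(\xi)\in\{\pm1\}^k$ for $\xi\in\Xi$, with the following properties.
\begin{enumerate}
\item[(G1)] There are $\alpha,\beta$ with $|\alpha|+|\beta|\le\kappa$ and $|\beta|\ge1/\kappa$ such that $\gamma_i(e(y(\xi)))^p=\alpha+\beta\xi_i$ for all $i$ and $\xi$.
\item[(G2)] If $|I|<r$, then $\gamma_i(e(y,I))$ does not depend on $y$ and is at most $\kappa/k$.
\item[(G3)] For every $v\in\R^M$, we have $\max_{\xi\in\Xi}\ip v\xi\ge\|v\|_1/\sqrt{3h}$.
\end{enumerate}
\end{definition}

Index the coordinates of $\R^{2k^2}$ by $\F_k^2\times\{\pm1\}$. Let $A_b:\R^{2k^2}\to\R^U$ be the restriction to the $b$-th curve, that is, $(A_bx)_{(j,\sigma)}=x_{(j,P_b(j),\sigma)}$. For $v\in\R^{B\times M}$ with rows $v_b$, define
\[
F_v(x)=\sum_{b=1}^B\sum_{i=1}^Mv_{b,i}\,\gamma_i(A_bx)^p.
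\]
The hard instance is $F_{\mathbf 1}$, in which all weights equal one.

\begin{lemma}\label{lem:reduction}
There is $c_1=c_1(p,\kappa)>0$ with the following property. If $|F_v(x)|\le c_1h^{-1/2}F_{\mathbf 1}(x)$ for all Boolean $x$, then $\|v_b\|_1\le M/4$ for every $b$. In particular, if $\eps\le c_1h^{-1/2}$, then every $\eps$-sparsifier of $F_{\mathbf 1}$ has size at least $3BM/4$.
\end{lemma}
\begin{proof}
Consider the query $x_{b,\xi}=A_b^Te(y(\xi))$. For $b'\ne b$ we have $A_{b'}x_{b,\xi}=e(y(\xi),I)$, where $I=\{j:P_b(j)=P_{b'}(j)\}$ has fewer than $r$ elements. By (G1) and (G2),
\[
F_{\mathbf 1}(x_{b,\xi})\le M\kappa+BM(\kappa/k)^p\le(\kappa+\kappa^p)M.
\]
By (G2), the terms with $b'\ne b$ do not depend on $\xi$. Therefore
\[
F_v(x_{b,\xi})-F_v(x_{b,-\xi})=2\beta\ip{v_b}\xi.
\]
It follows that $|\ip{v_b}\xi|\le c_1h^{-1/2}\kappa(\kappa+\kappa^p)M$ for all $\xi\in\Xi$. By (G3), $\|v_b\|_1\le\sqrt3c_1\kappa(\kappa+\kappa^p)M$, which is at most $M/4$ for small $c_1$.

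For a sparsifier $w$, apply this to $v=w-\mathbf 1$. Each vanishing weight $w_{b,i}$ contributes $1$ to $\|v_b\|_1$.
\end{proof}

\subsection{A Submodular Gadget}

For $S\subseteq U$, define $\zeta(S)\in\{-1,0,1\}^k$ by $\zeta(S)_j=\mathbf 1_{\{(j,1)\in S\}}-\mathbf 1_{\{(j,-1)\in S\}}$. Let $\chi(t)=(|t|-3k/4)_+^2$. For $Z\subseteq Y$, put
\[
f_Z(S)=|S|(2k-|S|)+\sum_{y\in Z}\chi\big(\ip y{\zeta(S)}\big).
\]

\begin{lemma}\label{lem:submod}
The function $f_Z$ is symmetric and submodular, and $f_Z(\emptyset)=0$.
\end{lemma}
\begin{proof}
Symmetry holds because $\zeta(U\setminus S)=-\zeta(S)$. For submodularity we must show, for distinct $u,u'\notin S$, that
\[
f_Z(S\cup\{u,u'\})-f_Z(S\cup\{u\})-f_Z(S\cup\{u'\})+f_Z(S)\le0.
\]
The first term of $f_Z$ contributes $-2$ to this difference. Adding an element changes $\ip y{\zeta(S)}$ by $\pm1$, and $\chi'$ is $2$-Lipschitz. So each $y$ contributes at most $2$, and it contributes nothing unless $|\ip y{\zeta(S)}|>3k/4-2$. For distinct $y,y'\in Y$,
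\[
|\ip y{\zeta(S)}|+|\ip{y'}{\zeta(S)}|\le\max_\pm\|y\pm y'\|_1=k+|\ip y{y'}|\le5k/4.
\]
Hence at most one $y$ contributes when $k\ge16$.
\end{proof}

The Lov\'asz extension $\hat f_Z(x)=\int_\R f_Z(\{u:x_u>t\})\,dt$ is convex and positively homogeneous~\cite{Lov83}. It is even because $f_Z$ is symmetric, so it is a seminorm. It agrees with $f_Z$ on Boolean vectors.

\begin{lemma}\label{lem:gadget}
Let $\ell=\lfloor k/400\rfloor$, and let $h$ be an integer with $1\le h\le e^{k/1000}$. There is an $(\ell h,h,C)$-gadget in which every $\gamma_i$ has the form $\hat f_Z/k^2$.
\end{lemma}
\begin{proof}
There is a multiset $\Omega\subseteq\{\pm1\}^h$ of size at most $16h^4$ whose uniform distribution is $4$-wise independent. To obtain it, evaluate a random polynomial of degree at most $3$ at $h$ points of a field of characteristic two and order at most $2h$, and apply a balanced map to $\{\pm1\}$. Let
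\[
\Xi=\{(\tau_1\omega,\dots,\tau_\ell\omega):\omega\in\Omega,\ \tau\in\{\pm1\}^\ell\}.
\]
Split $v\in\R^{\ell h}$ into pieces $v^1,\dots,v^\ell\in\R^h$. By Lemma~\ref{lem:moments},
\[
\max_{\xi\in\Xi}\ip v\xi\ge\E_\omega\sum_{j}|\ip{v^j}\omega|\ge\frac1{\sqrt3}\sum_j\|v^j\|_2\ge\frac{\|v\|_1}{\sqrt{3h}},
\]
which is (G3).

Since $|\Xi|\le2^\ell\cdot16h^4\le|Y|$, we can choose an injection $\xi\mapsto y(\xi)\in Y$. Set $Z_i=\{y(\xi):\xi_i=1\}$ and $\gamma_i=\hat f_{Z_i}/k^2$. Then $\gamma_i(e(y(\xi)))$ equals $17/16$ if $\xi_i=1$ and equals $1$ otherwise. This gives (G1). If $|I|<r$, all the $\chi$-terms vanish at $e(y,I)$. Thus $\gamma_i(e(y,I))=|I|(2k-|I|)/k^2\le2r/k$, which is (G2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Let $k$ be the largest power of two with $2k^2\le d$, and let $h=\lfloor(c_1/2\eps)^2\rfloor$. If $c$ is small enough, the assumption $e^{-c\sqrt d}\le\eps\le c$ ensures that $k$ is large and that $1\le h\le e^{k/1000}$. By Lemmata~\ref{lem:reduction} and~\ref{lem:gadget}, every sparsifier has size at least $3B\ell h/4=\Omega(k^{p+1}/\eps^2)$.
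\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:submod}]
Every term in the instance above is the Lov\'asz extension of a symmetric submodular function on a hyperedge. This gives the lower bound. The upper bound is Theorem~\ref{thm:ub} with $p=2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bits}]
For the upper bound, store the sparsifier of Theorem~\ref{thm:ub}. Its nonzero weights are powers of two bounded by $n^{O(1)}$ (Section~\ref{sec:halving}).

For the lower bound, use the same $BM$ seminorms as above. Fix the randomness of the sketch so that it is correct on a $0.9$ fraction of the inputs $w\in\{0,1\}^{B\times M}$. If two such inputs $w,w'$ produce the same memory contents, then $|F_{w-w'}|\le2\eps F_{\mathbf 1}$. By Lemma~\ref{lem:reduction}, they differ in at most $BM/4$ positions. A Hamming ball of this radius has at most $2^{0.82BM}$ points, so the sketch uses $\Omega(BM)$ bits.
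\end{proof}

\section{Linear Embeddings}

This section proves Theorem~\ref{thm:embed}. For the upper bound, approximate a basis of the subspace by simple functions. This embeds it into some $\ell_p^n(X)$ with distortion arbitrarily close to $1$, and Theorem~\ref{thm:ub} then applies.

For the lower bound, let $k$ be the largest power of two with $k^2\le d$. It suffices to find a hard subspace of dimension $k^2$. Take $B$, $P_b$ and $Y$ from Lemma~\ref{lem:design}, and set
\[
\ell=\lfloor k/600\rfloor,\qquad h=\lfloor c_2/\eps^2\rfloor,\qquad M=2\ell h,\qquad n=BM,
\]
where $c_2>0$ is a small constant fixed below. Thus $n=\Theta(d^{(p+1)/2}/\eps^2)$.

\subsection{A Random Norm}

For $u\in\R^k$, let $\tau(u)$ be the sum of the $5k/8$ largest values $|u_j|$. This is a norm, and $\frac58\|u\|_1\le\tau(u)\le\|u\|_1$. The space $X$ consists of the vectors $u=(u_\iota)$ with components $u_\iota\in\R^k$, indexed by $\iota\in[B]\times[M]$. Let $Z(\iota,y)$, for $y\in Y$, be independent uniform bits. We call $y$ the \emph{label} of the bit $Z(\iota,y)$. Define
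\[
\|u\|_\circ=\sum_\iota\tau(u_\iota),\qquad
\|u\|_Z=\max\Big\{\|u\|_\circ,\ \max_{Z(\iota,y)=1}|\ip y{u_\iota}|\Big\}.
\]
Then $\frac58\|u\|_1\le\|u\|_Z\le\|u\|_1$.

\begin{lemma}\label{lem:onebit}
For each $u$, at most one pair $(\iota,y)$ satisfies $|\ip y{u_\iota}|>\|u\|_\circ$. Consequently,
\[
\|u\|_Z^p=\|u\|_\circ^p+\sum_{\iota,y}Z(\iota,y)\big(|\ip y{u_\iota}|^p-\|u\|_\circ^p\big)_+,
\]
and at most one of the coefficients in this sum is nonzero.
\end{lemma}
\begin{proof}
For distinct $y,y'\in Y$, each of the vectors $y\pm y'$ has at most $5k/8$ nonzero entries, all of modulus $2$. Hence $|\ip y{u_\iota}|+|\ip{y'}{u_\iota}|\le2\tau(u_\iota)\le2\|u\|_\circ$. For $\iota\ne\iota'$ and any $y,y'$, we have $|\ip y{u_\iota}|+|\ip{y'}{u_{\iota'}}|\le\frac85(\tau(u_\iota)+\tau(u_{\iota'}))\le2\|u\|_\circ$.
\end{proof}

In this section the coordinates of $\R^{k^2}$ are indexed by $\F_k^2$, and $(A_bx)_j=x_{(j,P_b(j))}$. Let $J_\iota:\R^k\to X$ be the inclusion of component $\iota$. The map $x\mapsto(J_{(b,i)}A_bx)_{b,i}$ is injective, because the constant curves cover the plane. Its image $E\subseteq\ell_p^n(X)$ is our hard subspace. The $p$-th power of its norm is
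\[
F(x)=\sum_{b,i}\|J_{(b,i)}A_bx\|_Z^p.
\]

Consider the queries $x_{b,y}=A_b^Ty$ for $y\in Y$. If $b'\ne b$, then $u=A_{b'}x_{b,y}$ has fewer than $r$ nonzero entries. So $\tau(u)=\|u\|_1<r$, and the corresponding terms do not depend on $Z$. Therefore
\begin{equation}\label{eq:source}
F(x_{b,y})=c_{b,y}+\big(1-(5/8)^p\big)k^p\sum_{i=1}^MZ((b,i),y)\le(1+r^p)Mk^p,
\end{equation}
where $c_{b,y}$ does not depend on $Z$.

\subsection{Ruling Out Small Embeddings}

A linear map from $E$ to $\ell_p^N(X)$ is a tuple $\mathbf U=(U_1,\dots,U_N)$ of $nk\times k^2$ matrices. Put $G_{\mathbf U}(x)=\sum_j\|U_jx\|_Z^p$, and let $L(U_j)$ be the sum of the Euclidean norms of the rows of $U_j$. Call $\mathbf U$ \emph{light} if $\sum_jL(U_j)\le nk/48$. This condition does not involve $Z$.

\begin{lemma}\label{lem:light}
There is $c_3>0$ such that, if $N\le c_3n$ and $G_{\mathbf U}\le2^pF$, then $\mathbf U$ is light.
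\end{lemma}
\begin{proof}
Let $x$ be uniform in $\{\pm1\}^{k^2}$, so that $F(x)\le nk^p$. By Lemma~\ref{lem:moments},
\[
\E\|U_jx\|_Z\ge\tfrac58\E\|U_jx\|_1\ge L(U_j)/3.
\]
Jensen's inequality gives $\sum_jL(U_j)^p\le3^p\E G_{\mathbf U}(x)\le6^pnk^p$. By H\"older's inequality,
\[
\sum_jL(U_j)\le6k\,n^{1/p}N^{1-1/p}\le6c_3^{1-1/p}nk.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:fixedU}
Fix a light tuple $\mathbf U$ with $N\le n$. With probability at least $1-\exp(-e^{k/200}/(6n))$ over $Z$, some query satisfies
\[
|F(x_{b,y})-G_{\mathbf U}(x_{b,y})|\ge\frac{Mk^p}{32\sqrt h}.
\]
\end{lemma}
\begin{proof}
By averaging, there is a curve $b$ such that the rows of $U_1,\dots,U_N$ belonging to the components $(b,1),\dots,(b,M)$ have total Euclidean norm at most $Mk/48$. Fix this $b$, and write
\[
\Delta_y=F(x_{b,y})-G_{\mathbf U}(x_{b,y}),\qquad m_i(y)=\sum_j\big\|(U_jx_{b,y})_{(b,i)}\big\|_1.
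\]
Lemma~\ref{lem:design}(ii) gives $\E_{y\in Y}\sum_im_i(y)\le\sqrt2Mk/48$. By Markov's inequality, $\sum_im_i(y)\le Mk/16$ for all $y$ in a set $Y'$ of size at least $|Y|/2$. For each $y\in Y'$, at least $M/2=\ell h$ indices $i$ have $m_i(y)\le k/8$.

By Lemma~\ref{lem:onebit}, $\Delta_y$ is an affine function of $Z$. For an index $i$ as above, the coefficient of $Z((b,i),y)$ in $G_{\mathbf U}(x_{b,y})$ is at most $m_i(y)^p\le k^p/8$. By~\eqref{eq:source}, its coefficient in $F(x_{b,y})$ is at least $3k^p/8$. Thus, in terms of the signs $2Z-1$, the function $\Delta_y$ has at least $\ell h$ coefficients that are at least $k^p/8$, all on bits with label $y$.

Next we make different queries independent. By Lemma~\ref{lem:onebit}, $G_{\mathbf U}(x_{b,y})$ depends on at most $N$ bits, while $F(x_{b,y})$ depends only on bits with label $y$. Join distinct $y,y'\in Y'$ if $\Delta_y$ depends on a bit with label $y'$. This graph has at most $N|Y'|$ edges. By Tur\'an's theorem, it has an independent set $Y''$ of size at least $|Y'|/(2N+1)\ge|Y|/(6n)$. Condition on all bits whose labels lie outside $Y''$. For $y\in Y''$, the variable $\Delta_y$ now depends only on bits with label $y$, so these variables are independent.

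Fix $y\in Y''$, and split $\ell h$ of its large coefficients into $\ell$ groups of size $h$. Condition also on the remaining bits with label $y$. By Lemma~\ref{lem:moments}, with probability at least $(3/32)^\ell\ge e^{-k/250}$, every group contributes at least $\sqrt h\,k^p/16$ in absolute value, with the same sign as the conditioned part of $\Delta_y$. In that case
\[
|\Delta_y|\ge\frac{\ell\sqrt h\,k^p}{16}=\frac{Mk^p}{32\sqrt h}.
\]
The probability that this fails for all $y\in Y''$ is at most $\exp(-e^{-k/250}|Y|/(6n))\le\exp(-e^{k/200}/(6n))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Let $N=\lfloor c_3n\rfloor$, where we may take $c_3\le1$. Let $\mathcal U$ be the set of light tuples whose entries are integer multiples of $\delta=(\eps/(nk))^{C}$. The entries of a light tuple are at most $nk$ in absolute value, so $\log|\mathcal U|\le(k/\eps)^{O(1)}$. If $\eps\ge e^{-c\sqrt d}$ with $c$ small, then $\log|\mathcal U|$ and $n$ are at most $e^{k/1000}$. By a union bound, some $Z$ satisfies the conclusion of Lemma~\ref{lem:fixedU} for every tuple in $\mathcal U$. Fix this $Z$.

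Suppose that $F\le G_{\mathbf U}\le(1+\eps)^pF$ for some tuple $\mathbf U$. Then $\mathbf U$ is light by Lemma~\ref{lem:light}. Rounding its entries toward zero gives a tuple $\mathbf U'\in\mathcal U$. At a query $x=x_{b,y}$ we have $\|U_jx\|_1\le nk^{3/2}$ and $\|(U_j-U_j')x\|_1\le\delta nk^2$. So rounding changes $G_{\mathbf U}(x)$ by at most $\eps Mk^p$, if the exponent in $\delta$ is large enough. By~\eqref{eq:source},
\[
|F(x_{b,y})-G_{\mathbf U'}(x_{b,y})|\le C'\eps Mk^p
\]
for every query, where $C'$ depends only on $p$. This contradicts the choice of $Z$ when $c_2<(32C')^{-2}$. Hence $E$ does not embed into $\ell_p^N(X)$ with distortion $1+\eps$.
\end{proof}

\section{Lower Bounds for Mixed Norms}

In this section $p=2$. A \emph{$(q,\delta)$-matching code} is a map $y:\{\pm1\}^M\to\{\pm1\}^{k_0}$ with the following property. For each $i\in[M]$, there are at least $\delta k_0$ disjoint subsets $S\subseteq[k_0]$, each of size at most $q$, such that $\prod_{j\in S}y(\xi)_j=\xi_i$ for all $\xi$. This is the standard normal form of a binary linear $q$-query locally decodable code~\cite{KT00,GKST06}. Efremenko's codes~\cite{Efr12} give, for absolute constants $q$ and $\delta$ and for arbitrarily large $M$, matching codes of length
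\begin{equation}\label{eq:efremenko}
k_0\le\exp\exp\big(O(\sqrt{\log M\log\log M})\big).
\end{equation}

\begin{lemma}\label{lem:ldc}
Given a $(q,\delta)$-matching code as above with $k_0$ sufficiently large, there is a sum $\sum_i\|A_ix\|_1^2$ in dimension $d=\Theta_q(k_0^2)$ for which every $\eps_0$-sparsifier has size $\Omega(dM)$. Here $\eps_0>0$ depends only on $q$ and $\delta$.
\end{lemma}
\begin{proof}
We may assume that $q$ is even. Append coordinates that always equal $1$, until the length is a power of two $k$ with $(q+1)k_0\le k\le2(q+1)k_0$. Using these coordinates, enlarge the decoding sets to size exactly $q$ while keeping them disjoint. For each $i$, keep a family $\mathcal M_i$ of exactly $\mu=\lceil\delta k_0\rceil$ sets. For $u\in\R^U$, let $\bar u_j=u_{(j,1)}-u_{(j,-1)}$, and define
\[
\gamma_i(u)=\frac1\mu\sum_{S\in\mathcal M_i}\ \sum_{\substack{\tau\in\{\pm1\}^S\\ \prod_j\tau_j=1}}\Big|\sum_{j\in S}\tau_j\bar u_j\Big|.
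\]
This is the $\ell_1$-norm of a linear image of $u$.

At $u=e(y(\xi))$ its value is $T_{\xi_i}$, where $T_{\pm1}$ is the sum of $|\tau_1+\dots+\tau_q|$ over the sign vectors with product $\pm1$. The second difference of $j\mapsto|q-2j|$ equals $4$ at $j=q/2$ and vanishes elsewhere. Hence
\[
|T_1-T_{-1}|=\Big|\sum_{j=0}^q(-1)^j\binom qj|q-2j|\Big|=4\binom{q-2}{q/2-1}\ne0.
\]
This gives (G1) with $\Xi=\{\pm1\}^M$, and (G3) holds with $h=1$. If $|I|\le1$, then $\gamma_i(e(y,I))$ is $0$ or $2^{q-1}/\mu$, independently of $y$. This gives (G2). Now apply Lemma~\ref{lem:reduction} with $B=k^2$ and $d=2k^2$.
\end{proof}

Theorem~\ref{thm:mixed} follows, since~\eqref{eq:efremenko} implies $\log M=\Omega((\log\log d)^2/\log\log\log d)$.

\begin{remark}\label{rem:ldc}
Suppose that $\ell_2(\ell_1)$ has sparsifiers of size $O_\eps(d^{3/2-\eta})$ for some $\eta>0$. By Lemma~\ref{lem:ldc}, binary linear locally decodable codes with any constant number $q$ of queries would then satisfy $M=O_{q,\delta}(k_0^{1-2\eta})$. We know of no such bound with an exponent independent of $q$.
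\end{remark}

\section{An $O(d^{(p+1)/2}\eps^{-2})$ Upper Bound}\label{sec:ub}

This section proves Theorem~\ref{thm:ub}. Any seminorm can be approximated, within a factor arbitrarily close to $1$, by one of the form
\[
g_i(x)=\max_{a\in\mathcal A_i}|\ip ax|,\qquad\mathcal A_i\subset\R^d\text{ finite}.
\]
So we may assume that $g_1,\dots,g_m$ have this form. Passing to a quotient, which only lowers $d$, we may also assume that they have no common kernel. Put $\bp=\min\{p,2\}$ and
\[
K=\Big\{x:\frac1m\sum_ig_i(x)^p\le1\Big\},\qquad
\|x\|=\Big(\frac1m\sum_ig_i(x)^{\bp}\Big)^{1/\bp}.
\]
Then $\|x\|\le1$ for $x\in K$.

\subsection{A Balanced Log-Concave Measure}

We construct a random vector at which smooth versions of most $g_i$ are $O(s)$, and whose distribution changes little under translation by a point of $K$.

\begin{lemma}\label{lem:noise}
Let $s\ge1$, $q\ge2$ and $\theta=\max\{1,s/q\}$. There are seminorms $\tilde g_i\le g_i$, numbers $s_i\ge s$, and an even convex function $V$ with $\int e^{-V}=1$, such that a random vector $z$ with density $e^{-V}$ satisfies the following.
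\begin{enumerate}
\item[(a)] $\frac1m\sum_is_i\le2s$.
\item[(b)] $\Pr\{\tilde g_i(z)>2s_i\}\le(\theta/s)^{\bp-1}$ for every $i$.
\item[(c)] $\E\big[|\ip az|^q/(\tilde g_i(z)^q+s^q)\big]\le1$ for every $i$ and every $a\in\mathcal A_i$.
\item[(d)] $\E\big[\frac12V(z+x)+\frac12V(z-x)-V(z)\big]\le1+2(d/s)\theta^{1-\bp}$ for every $x\in K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal D$ be the compact convex set of parameters $\omega=(\mu_i,s_i)_{i\le m}$, where $\mu_i$ is a probability vector on $\mathcal A_i$ and $s_i\in[s,2ms]$. For $\omega\in\mathcal D$, define
\[
\tilde g_i(z)=\Big(\sum_{a\in\mathcal A_i}\mu_i(a)|\ip az|^q\Big)^{1/q},\qquad
y_i(z)=\frac{\tilde g_i(z)-s_i}\theta,\qquad
\phi(y)=\frac{y_+^{\bp}}{\bp},
\]
\[
V(z)=\|z\|+\frac{d\theta}{ms}\sum_{i=1}^m\phi(y_i(z))+\text{const},
\]
with the constant chosen so that $\int e^{-V}=1$. The function $V$ is even and convex. With $z$ drawn from $e^{-V}$, put
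\[
\pi_i=\E\phi'(y_i(z)),\qquad T_{i,a}=\E\frac{|\ip az|^q}{\tilde g_i(z)^q+s^q}.
\]
These quantities are continuous in $\omega$, by dominated convergence.

Let $\Psi(\omega)$ be the vector with coordinate $T_{i,a}$ in the position of $\mu_i(a)$ and coordinate $\pi_i-1$ in the position of $s_i$. By Brouwer's theorem, the map that sends $\omega$ to the Euclidean projection of $\omega+\Psi(\omega)$ onto $\mathcal D$ has a fixed point. At this point, $\ip{\Psi(\omega)}{\omega'-\omega}\le0$ for all $\omega'\in\mathcal D$. Equivalently, for every $i$,
\begin{equation}\label{eq:vi}
\max_aT_{i,a}=\sum_a\mu_i(a)T_{i,a},\qquad
\pi_i>1\Rightarrow s_i=2ms,\qquad
\pi_i<1\Rightarrow s_i=s.
\end{equation}
The first condition gives (c), since its right-hand side equals $\E[\tilde g_i^q/(\tilde g_i^q+s^q)]\le1$.

Differentiating $\int e^{-V(tz)}\,dz=t^{-d}$ at $t=1$ gives
\[
d=\E\|z\|+\frac d{ms}\sum_i\E\big[\phi'(y_i(z))\,\tilde g_i(z)\big]\ge\frac d{ms}\sum_i\pi_is_i,
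\]
because $\tilde g_i(z)>s_i$ whenever $\phi'(y_i(z))>0$. Thus $\sum_i\pi_is_i\le ms$. By~\eqref{eq:vi}, this forces $\pi_i\le1$ for all $i$, with equality whenever $s_i>s$. Hence the $s_i$ that exceed $s$ sum to at most $ms$, which proves (a). If $\tilde g_i(z)>2s_i$, then $\phi'(y_i(z))>(s/\theta)^{\bp-1}$. So (b) follows from $\pi_i\le1$ and Markov's inequality.

It remains to prove (d). Fix $x\in K$, and let $u_i=g_i(x)$ and $\delta_\pm=y_i(z\pm x)-y_i(z)$. Then $|\delta_\pm|\le u_i/\theta$. If $\phi'(y_i(z))>0$, then $\tilde g_i(z)\ge s$, and Lemma~\ref{lem:smooth} yields
\[
\frac{\tilde g_i(z+x)+\tilde g_i(z-x)}2\le\sqrt{\tilde g_i(z)^2+qu_i^2}\le\tilde g_i(z)+\frac{qu_i^2}s.
\]
In that case, therefore, $(\delta_++\delta_-)/2\le\min\{u_i,qu_i^2/s\}/\theta$. Since $\phi'$ is H\"older continuous with exponent $\bp-1$ and constant $1$, we have $\phi(y+\delta)\le\phi(y)+\phi'(y)\delta+|\delta|^{\bp}$. Using $\pi_i\le1$, we find that the left-hand side of (d) is at most
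\[
\|x\|+\frac{d\theta}{ms}\sum_i\left(\frac{\min\{u_i,qu_i^2/s\}}\theta+\frac{u_i^{\bp}}{\theta^{\bp}}\right)
\le1+\frac ds\left(\frac1m\sum_i\min\{u_i,qu_i^2/s\}+\theta^{1-\bp}\right).
\]
If $\theta=1$, the last average is at most $\frac1m\sum_iu_i\le1$. If $\theta=s/q$, then $\min\{u_i,u_i^2/\theta\}\le u_i^{\bp}\theta^{1-\bp}$. In both cases the average is at most $\theta^{1-\bp}$.
\end{proof}

\subsection{Covering Numbers}

Let $\lambda=2p+\ln d$ and $\eta=(\bp-1)/(4\bp)$. For $J\subseteq[m]$, define the seminorm
\[
\|x\|_J=\Big(\frac1m\sum_{i\in J}g_i(x)^\lambda\Big)^{1/\lambda}.
\]
Let $H_J(\rho)$ be the logarithm of the least number of $\|\cdot\|_J$-balls of radius $\rho$, centered in $K$, that cover $K$.

\begin{lemma}\label{lem:entropy}
Suppose that $d$ is sufficiently large in terms of $p$. Let $d^\eta\le s\le d^{1/\bp}$ and $\Lambda\ge1$. There is a set $J\subseteq[m]$ with $|J|\ge(1-2/\Lambda)m$ such that
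\[
H_J(C_0\Lambda s)\le C+C\,\frac ds\min\Big\{1,\Big(\frac d{s^2}\Big)^{\bp-1}\Big\},
\]
where $C_0\ge1$ depends only on $p$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:noise} with $q=20d/s$, and let $\nu$ be the law of $z$. Then $q\ge d^{1-1/\bp}\ge2\lambda$ and $s/\theta=\min\{s,q\}\ge d^\eta$. Let $\kappa=1+2(d/s)\theta^{1-\bp}\le3d/s$, and let $J=\{i:s_i\le\Lambda s\}$. By (a), $J$ has the required size.

For $i\in J$, property (b) gives $\Pr\{\tilde g_i(z)>2\Lambda s\}\le d^{-\eta(\bp-1)}$. By Lemma~\ref{lem:borell},
\[
\Pr\{\tilde g_i(z)>2\Lambda st\}\le e^{-ct\ln d}\qquad\text{for all }t\ge1.
\]
Since $\lambda=O(\ln d)$, the $L_{2\lambda}$-norm of $\tilde g_i(z)$ is $O(\Lambda s)$. The same is true of $W_i(z)=(\tilde g_i(z)^q+s^q)^{1/q}$. By Markov's inequality, there is a constant $C_1\ge1$ such that, with probability at least $3/4$,
\begin{equation}\label{eq:event0}
\Big(\frac1m\sum_{i\in J}W_i(z)^{2\lambda}\Big)^{1/(2\lambda)}\le C_1\Lambda s.
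\end{equation}

Put $C_0=2eC_1$ and $P=\lfloor2e^{2\kappa}\rfloor+1$. Suppose that $x_1,\dots,x_P\in K$ have pairwise $\|\cdot\|_J$-distances greater than $C_0\Lambda s$. For each pair $l<l'$ and each $i\in J$, choose $a_i^{ll'}\in\mathcal A_i$ with $|\ip{a_i^{ll'}}{x_l-x_{l'}}|=g_i(x_l-x_{l'})$. By (c), Markov's inequality and a union bound, with probability at least $3/4$ all pairs satisfy
\begin{equation}\label{eq:event1}
\frac1m\sum_{i\in J}\frac{|\ip{a_i^{ll'}}z|^q}{W_i(z)^q}\le4P^2\le36e^{4\kappa}\le e^q.
\end{equation}
Let $S$ be the set of $z$ that satisfy both~\eqref{eq:event0} and~\eqref{eq:event1}. Then $S=-S$ and $\nu(S)\ge1/2$. For $z\in S$, H\"older's inequality and $q\ge2\lambda$ give
\[
\Big(\frac1m\sum_{i\in J}|\ip{a_i^{ll'}}z|^\lambda\Big)^{1/\lambda}\le eC_1\Lambda s.
\]
If $x_l+z=x_{l'}+z'$ with $z,z'\in S$, it follows that $\|x_l-x_{l'}\|_J\le2eC_1\Lambda s$, which is false. So the translates $x_l+S$ are pairwise disjoint.

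On the other hand, fix $x\in K$ and let $Q(z)=\frac12V(z+x)+\frac12V(z-x)-V(z)$, which is nonnegative by convexity. Using the symmetry of $S$ and $V$, then Jensen's inequality, and then (d), we get
\[
\nu(x+S)=\int_S\frac{e^{-V(z+x)}+e^{-V(z-x)}}2\,dz\ge\int_Se^{-Q}\,d\nu\ge\nu(S)\,e^{-\E Q/\nu(S)}\ge\frac12e^{-2\kappa}.
\]
Disjointness now implies $P\le2e^{2\kappa}$, a contradiction.

A maximal separated subset of $K$ therefore has fewer than $P$ points, and it provides a cover. Thus $H_J(C_0\Lambda s)\le2\kappa+1$. Finally, $\theta=\max\{1,s^2/(20d)\}$, which gives the stated bound.
\end{proof}

\subsection{Halving}\label{sec:halving}

\begin{lemma}\label{lem:halving}
There are a set $J\subseteq[m]$ with $|J|\ge m/2$ and signs $(\sigma_i)_{i\in J}$ such that, for all $x\in\R^d$,
\[
\Big|\sum_{i\in J}\sigma_ig_i(x)^p\Big|\le C\sqrt{\frac{d^{(p+1)/2}}m}\ \sum_{i=1}^mg_i(x)^p.
\]
\end{lemma}
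\begin{proof}
By Lemma~\ref{lem:sens} with exponent $\bp$, we have $\frac1m\sum_i\sup_Kg_i^{\bp}\le d$. Let $T=(4d)^{1/\bp}$ and $J'=\{i:\sup_Kg_i\le T\}$. Then $|J'|\ge3m/4$.

If $d$ is too small for Lemma~\ref{lem:entropy}, let $J=J'$. Otherwise, consider the integers $j$ with $d^\eta\le2^j\sqrt d\le d^{1/\bp}$. For each of them, apply that lemma with
\[
s=2^j\sqrt d,\qquad\Lambda=\Lambda_j=32(1+|j|)^2.
\]
Let $J$ be the intersection of $J'$ with all the resulting sets. Since $\sum_j2/\Lambda_j\le1/4$, we have $|J|\ge m/2$. Shrinking the index set only decreases $\|\cdot\|_J$, so all the covering bounds hold for $J$.

\medskip\noindent\emph{The entropy integral.} We claim that
\begin{equation}\label{eq:integral}
\int_0^T\sqrt{H_J(\rho)}\,\rho^{\bp/2-1}\,d\rho\le Cd^{(\bp+1)/4}.
\end{equation}
Since $\|x\|_J\le T$ on $K$, comparing volumes gives $H_J(\rho)\le d\log(3T/\rho)$ for $\rho\le T$. This proves the claim for bounded $d$.

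For large $d$, let $\rho_j=C_0\Lambda_j2^j\sqrt d$, and let $j_0$ be the smallest index considered. Then $\rho_{j_0}\le Cd^\eta\log^2d$. By the volume bound, the range $\rho\le\rho_{j_0}$ contributes at most $Cd^{1/2+\eta\bp/2}\log^3d$. This is $O(d^{(\bp+1)/4})$, because $\eta\bp/2=(\bp-1)/8$.

We have $\rho_{j+1}\le8\rho_j$, and the last $\rho_j$ is at least $T$. So every remaining $\rho\le T$ lies in some interval $[\rho_j,8\rho_j]$, and this range contributes at most $C\sum_j\rho_j^{\bp/2}\sqrt{H_J(\rho_j)}$. By Lemma~\ref{lem:entropy},
\[
\rho_j^{\bp}H_J(\rho_j)\le C\Lambda_j^{\bp}\Big(d+d^{(\bp+1)/2}\,2^{-(\bp-1)|j|}\Big).
\]
After taking square roots, the first terms sum to $O(\sqrt d\log^3d)$, and the second terms sum to $O(d^{(\bp+1)/4})$. Since $\bp>1$, this proves~\eqref{eq:integral}.

\medskip\noindent\emph{The increments.} Let $x,x'\in K$ and $w_i=\max\{g_i(x),g_i(x')\}$. Then $\frac1m\sum_iw_i^p\le2$, and $w_i\le T$ for $i\in J$. For $i\in J$,
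\[
\big(g_i(x)^p-g_i(x')^p\big)^2\le CT^{p-\bp}\,w_i^p\,g_i(x-x')^{\bp}.
\]
For $p\ge2$ this is the mean value theorem. For $p\le2$ it follows from $|a^p-b^p|\le(a^{p/2}+b^{p/2})|a-b|^{p/2}$. Apply H\"older's inequality with exponent $\lambda/\bp$ and its conjugate $t=\lambda/(\lambda-\bp)$. This gives
\[
\frac1m\sum_{i\in J}w_i^p\,g_i(x-x')^{\bp}\le\big(2T^{p(t-1)}\big)^{1/t}\|x-x'\|_J^{\bp}\le2(4d)^{p/\lambda}\|x-x'\|_J^{\bp}\le C\|x-x'\|_J^{\bp}.
\]
Hence the vectors $(g_i(x)^p/m)_{i\in J}$ and $(g_i(x')^p/m)_{i\in J}$ are at Euclidean distance at most
\[
Cm^{-1/2}\,T^{(p-\bp)/2}\,\|x-x'\|_J^{\bp/2}.
\]

By Lemma~\ref{lem:dudley} and~\eqref{eq:integral}, independent uniform signs satisfy
\[
\E\sup_{x\in K}\Big|\frac1m\sum_{i\in J}\sigma_ig_i(x)^p\Big|\le Cm^{-1/2}\,T^{(p-\bp)/2}\,d^{(\bp+1)/4}\le C\sqrt{\frac{d^{(p+1)/2}}m}.
\]
The last step is immediate for $p\le2$, and it uses $T=2\sqrt d$ for $p\ge2$. Choose signs that achieve this bound. The lemma follows by homogeneity.
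\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ub}]
Let $D=d^{(p+1)/2}$. Suppose that the current sum has $m>C'D/\eps^2$ terms with nonzero weights, where $C'$ is a large constant. Absorb the weights into the seminorms and apply Lemma~\ref{lem:halving}. Negating all signs if necessary, we may assume that at least half of them equal $-1$. Multiply the weight of each $i\in J$ by $1+\sigma_i$. This leaves at most $3m/4$ terms, and it changes the sum by a factor $1\pm C\sqrt{D/m}$ at every $x$.

Repeat until at most $C'D/\eps^2$ terms remain. The numbers of terms decrease geometrically, so the relative errors add up to $O(\eps/\sqrt{C'})$. For large $C'$, the result is an $\eps$-sparsifier. Starting from $n$ terms there are $O(\log n)$ rounds, so every nonzero weight is a power of two bounded by $n^{O(1)}$.
\end{proof}

\end{document}
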